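\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}

\title[Dimension-free heat kernel estimates]{Dimension-free heat kernel estimates on semi-infinite Lie groups}
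\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider elliptic and hypoelliptic heat kernel measures on nilpotent semi-infinite Lie groups of any step. We prove the gradient bound $|\nabla P_tf|\le\kappa P_t|\nabla f|$ with a constant that depends only on the dimension of the commutator algebra. It gives quasi-invariance under the full Cameron-Martin subgroup, curvature-free $L^p$ bounds for the Radon-Nikodym derivatives, and a logarithmic Sobolev inequality with constant linear in time. We also obtain integration by parts formulae of every order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We extend Melcher's quasi-invariance theorem for semi-infinite Lie groups \cite{M} to hypoelliptic Brownian motions, and we remove the curvature from its estimates. Both improvements come from a gradient bound on finite dimensional nilpotent groups whose constant does not depend on the number of generators.

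Here is the setting; full definitions are in Sections \ref{s.semi} and \ref{s.BM}. Let $(W,H,\mu)$ be an abstract Wiener space, and let $\g=W\oplus\fv$ be a nilpotent Lie algebra whose bracket is continuous and takes values in the $N$-dimensional space $\fv$. Write $G$ for the associated group and $G_{CM}=H\oplus\fv$ for its Cameron-Martin subgroup. In \cite{M}, the Brownian motion on $G$ is driven in all directions of $H\oplus\fv$. Its law $\nu_t$ is shown to be quasi-invariant under left and right translation by $h\in G_{CM}$, with Radon-Nikodym derivatives satisfying
\begin{equation}\label{e.old}
\|\mathcal Z_h\|_{L^p(\nu_t)}\le\exp\left(\frac{Kt}{e^{Kt}-1}\cdot\frac{p-1}{2t}\,d_{CM}(\e,h)^2\right).
\end{equation}
Here $d_{CM}$ is the Riemannian distance and $K\le0$ is a lower bound for the Ricci curvature. The same paper gives a logarithmic Sobolev inequality for cylinder polynomials, with constant $2(1-e^{-Kt})/K$. These bounds deteriorate as $|K|t\to\infty$, and they give nothing when the noise in $\fv$ is switched off.

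We drive the process only in the directions of $\cH=H\oplus\fv_0$, where $\fv_0\subset\fv$ is any subspace, possibly $\{0\}$, such that $\cH$ generates $H\oplus\fv$. Let $\nabla$ and $d_\cH$ be the horizontal gradient and distance. In Theorems \ref{t.quasi} and \ref{t.logsob} we show that $\nu_t$ is still quasi-invariant under $G_{CM}$, and that there is a constant $\kappa$, \emph{depending only on $N$}, such that for all $t>0$
\begin{align}
\|\mathcal Z_h\|_{L^p(\nu_t)}&\le\exp\left(\kappa^2\,\frac{p-1}{2t}\,d_\cH(\e,h)^2\right),\label{e.A}\\
|\nabla P_tf|&\le\kappa\,P_t|\nabla f|,\label{e.B}\\
\mathrm{Ent}_{\nu_t}(f^2)&\le2\kappa^2t\int_G|\nabla f|^2\,d\nu_t.\label{e.C}
\end{align}
Theorem \ref{t.ibp} gives integration by parts formulae of all orders and the closability of $\nabla$, which was left open at the end of \cite{M}. Our $\kappa$ is not explicit, so in the elliptic case \eqref{e.old} remains the better bound when $|K|t$ is small. The dependence on $N$ cannot be removed; see Remark \ref{r.sharp}.

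The closest results are of two kinds. In step two, hypoelliptic quasi-invariance was proved by Baudoin, Gordina and Melcher \cite{BGM}, and smoothness by Driver, Eldredge and Melcher \cite{DEM}, who ask in their last section about step three and higher. In finite dimensions, \eqref{e.B} is H.-Q.~Li's inequality, first proved on the Heisenberg group \cite{Li}; see also \cite{BBBC}. Baudoin and Yang \cite{BY} recently derived it from a Li--Yau inequality on every Lie group of polynomial growth. On Carnot groups their constant depends only on the homogeneous dimension. That dimension tends to infinity along the finite dimensional approximations of $G$, so their bound does not pass to the limit. Theorem \ref{t.grad} replaces it by $\dim[\g,\g]$, and needs no stratification. As far as we know, dimension-free forms of \eqref{e.B} and \eqref{e.C} on hypoelliptic nilpotent groups were available only for groups built from low dimensional ones by products and quotients \cite{GL,BGS}. Thus these two inequalities are new already for general Heisenberg-like groups.

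Section \ref{s.prelim} contains notation and two lemmas on free nilpotent groups. In Section \ref{s.semi} we show that all but boundedly many horizontal directions have central brackets. We use this to construct a partial sub-Laplacian $\Delta_A$ of bounded trace whose commutator with the full sub-Laplacian is controlled by $\Delta_A$ itself.

In Section \ref{s.BM} we construct the Brownian motion and prove two estimates for it. Certain central logarithmic derivatives of the heat kernel are bounded, and boundedly many coordinates may be run for a short extra time at bounded cost.

In Section \ref{s.grad} we deduce bounds on the derivatives of $\log P_tf$, including an almost sharp lower bound on its Hessian. These allow us to move $\Delta_A$ through the semigroup by Gronwall's inequality, and an isoperimetric argument then gives \eqref{e.B} in finite dimensions. The proof does not use the results of \cite{BY}. Section \ref{s.hkm} passes to infinite dimensions.

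For the elliptic theory in step two, where the approximation scheme used here was set up, see \cite{DG,DoM}.

\section{Preliminaries}\label{s.prelim}

\subsection{Abstract Wiener spaces}\label{s.wiener}

Let $(W,H,\mu)$ be a real abstract Wiener space. Let $H_*$ be the dense subspace of those $k\in H$ for which $\langle\cdot,k\rangle_H$ extends continuously to $W$. We use two standard facts; see \cite{Bog,DG} and \cite[Section 3.2]{M}. If $\{k_i\}\subset H_*$ is an orthonormal basis of $H$, then $\sum_{i\le n}\langle w,k_i\rangle k_i\to w$ in $L^p(\mu;W)$ for all $p<\infty$. Also, continuous linear and bilinear maps from $W$ to a finite dimensional space are Hilbert-Schmidt on $H$.

\subsection{Finite dimensional nilpotent groups}

Fix an integer $N\ge1$.

\begin{defn}
An \emph{$N$-structure} $(G,\cH)$ consists of a finite dimensional, connected, simply connected nilpotent Lie group $G$ with $\dim[\g,\g]\le N$, and a subspace $\cH\subset\g$ which generates $\g$ and carries an inner product.
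\end{defn}

Such a group has step at most $N+1$. We use exponential coordinates and identify elements of $\g$ with left invariant vector fields. For an orthonormal basis $\{e_i\}$ of $\cH$ and a symmetric operator $\Sigma$ on $\cH$, put
\[
\nabla f=\sum_i(e_if)e_i,\qquad \Delta_\Sigma=\sum_{i,k}\langle\Sigma e_i,e_k\rangle e_ie_k,\qquad\Delta=\Delta_{\mathrm{Id}}.
\]
The \emph{development} of a continuous $\g$-valued semimartingale $b$ is the solution of the Stratonovich equation $dg=g\circ db$, $g_0=\e$. Brownian motion $g_t$ on $G$ is the development of a standard Brownian motion in $\cH$. Its semigroup $P_tf(x)=\E f(xg_t)$ has generator $\Delta/2$. The law $\nu_t$ of $g_t$ has a strictly positive Schwartz density $p_t$, and $p_t(x^{-1})=p_t(x)$; see \cite{VSC}.

\begin{notation}
Unless we say otherwise, constants $c,C\in(0,\infty)$ depend only on $N$ and on the parameters named in the statement at hand. They never depend on the $N$-structure. Multiplying the inner product by a constant rescales time and gives another $N$-structure. An estimate proved for all $N$-structures at $t=1$ and $x=\e$ therefore holds, in scaled form, for all $t$ and $x$.
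\end{notation}

\subsection{Free nilpotent groups}

Let $\K$ be the free nilpotent group of step $N+1$ over $\R^d$. In this subsection constants may depend on $d$. Write $\delta_s$ for the dilations, $Q$ for the homogeneous dimension, and $|y|=\max_i|y_i|^{1/\deg y_i}$. Let $\xi_t$ be the development of a Brownian motion $\beta$ in $\R^d$. Its density $q_t$ satisfies \cite[Chapter IV]{VSC}
\begin{equation}\label{e.gauss}
c\,t^{-Q/2}e^{-C|y|^2/t}\le q_t(y)\le C\,t^{-Q/2}e^{-c|y|^2/t}.
\end{equation}
We also use the parabolic Harnack inequality \cite{VSC,KPP} in the following form. For each compact $\mathcal K\subset(-\infty,0)\times\K$ there are $M$ and $C$ such that $\sup_{\mathcal K}w\le Cw(0,\e)$ for every nonnegative solution of $\partial_tw=\frac12\Delta w$ near $[-M,0]\times\K$.

\begin{lem}\label{l.mall}
There is $L=L(d,N)\ge1$ with the following property. Let $j\ge0$, $b\ge1$ and $r\le N$. Let $\Phi:\K\times\R^r\to[0,\infty)$ be smooth, with all derivatives of polynomial growth, and suppose that
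\[
|\partial_z^\alpha\Phi(y,z)|\le be^{b|z|}\Phi(y,0)\qquad\text{for }|\alpha|\le j+1.
\]
Let $a=\int_0^1\Xi_s\,d\beta_s\in\R^r$, where $\Xi$ is deterministic and $\|\Xi\|_{L^2}\le\eta$. Let $\hat\cY$ be a product of $j$ right invariant vector fields, given by unit vectors of $\R^d$ and acting on $y$. Then, with $C=C(d,N,j,b)$,
\begin{align*}
|\E\,\hat\cY\Phi(\xi_1,0)|&\le C\,\E\,\Phi(\xi_L,0),\\
|\E\,\hat\cY\Phi(\xi_1,a)-\E\,\hat\cY\Phi(\xi_1,0)|&\le C\eta e^{C\eta^2}\,\E\,\Phi(\xi_L,0).
\end{align*}
\end{lem}

\begin{proof}
The vector $\xi_1$ is smooth and nondegenerate in the sense of Malliavin; see \cite[Chapter 2]{Nu} and \cite{M08}. Write $D$ for the Malliavin derivative and $\|\cdot\|_{k,p}$ for the Sobolev norms. We claim that for $0\le\Psi\in\mathbb D^\infty$ and Borel $\phi\ge0$,
\begin{equation}\label{e.weight}
\E[\Psi\phi(\xi_1)]\le C\|\Psi\|_{k,p}\,\E\,\phi(\xi_L),
\end{equation}
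where $C,k,p,L$ depend only on $\K$. Indeed, integrate by parts once in each coordinate. The measure $\phi\mapsto\E[\Psi\phi(\xi_1)]$ then has density $\pm\E[\Psi^\sharp1_{O_y}(\xi_1)]$, where $\|\Psi^\sharp\|_2\le C\|\Psi\|_{k,p}$ and $O_y$ is the orthant with vertex $y$ pointing away from the origin. Every point of $O_y$ has norm at least $|y|$. By Cauchy-Schwarz and \eqref{e.gauss}, the density is at most $C\|\Psi\|_{k,p}e^{-c|y|^2}$. This is at most $C\|\Psi\|_{k,p}q_L(y)$ when $L$ is large, proving \eqref{e.weight}.

By nondegeneracy there are $l_i\in\mathbb D^\infty(L^2([0,1],\R^d))$ such that the derivative of $\xi_1$ in the direction $l_i$ is the $i$th coordinate vector. If $\Upsilon$ is a derivative of $\Phi$ and $\theta\in[0,1]$, then
\begin{equation}\label{e.mibp}
\E[\Psi\,\partial_{y_i}\Upsilon]=\E[D^*(\Psi l_i)\Upsilon]-\theta\sum_{n=1}^r\E[\Psi\langle Da_n,l_i\rangle\partial_{z_n}\Upsilon],
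\end{equation}
with $\Upsilon$ and its derivatives evaluated at $(\xi_1,\theta a)$.

The difference in the second estimate equals $\sum_n\int_0^1\E[a_n\hat\cY\partial_{z_n}\Phi(\xi_1,\theta a)]\,d\theta$, and $\hat\cY$ has polynomial coefficients. Use \eqref{e.mibp} to remove all $y$-derivatives. This leaves a bounded number of terms $\E[\Psi\,\partial_z^\alpha\Phi(\xi_1,\theta a)]$ with $|\alpha|\le j+1$, in which each Sobolev norm of $\Psi$ is at most $C\eta(1+\eta)^j$. We may assume $\eta>0$. Each term is at most $b\eta\,\E[\Psi'\Phi(\xi_1,0)]$ in absolute value, where
\[
\Psi'=(1+\eta^{-2}\Psi^2)\prod_n2\cosh(ba_n),\qquad\|\Psi'\|_{k,p}\le Ce^{C\eta^2}.
\]
Now apply \eqref{e.weight}. The first estimate follows in the same way from \eqref{e.mibp} with $\theta=0$ and $|\Psi|\le1+\Psi^2$.
\end{proof}

The next lemma rests on the fact that extremal positive ancient solutions are exponentials. This is due to Kogoj, Pinchover and Polidoro \cite{KPP}, and the argument goes back to Margulis \cite{Mar}. We recall it in the proof.

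\begin{lem}\label{l.ancient}
For all $\eps>0$ and $C_0<\infty$ there is $M\ge1$ with the following property. If $w\ge0$ solves $\partial_tw=\frac12\Delta w$ on $(-M,\infty)\times\K$ and $w(1,\e)\le C_0$, then
\[
(Y-\lambda)^2w(0,\e)\ge-\eps
\]
for all unit vectors $Y\in\R^d$ and all $|\lambda|\le C_0$.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the cone of nonnegative solutions on $(-\infty,1)\times\K$. Suppose that there are counterexamples with $M\to\infty$. By the Harnack inequality and hypoellipticity, a subsequence converges in $C^\infty_{\mathrm{loc}}$ to some $w\in\mathcal C$, and $(Y-\lambda)^2w(0,\e)<0$ for some $Y$ and $\lambda$. The same two facts show that $\mathcal C$ is a closed cone of positive Radon measures on which the vague and $C^\infty_{\mathrm{loc}}$ topologies agree. Such a cone is the closed convex hull of its extreme rays \cite[\S30]{Cho}. We may therefore take $w$ extremal.

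For $s>0$, the solution $w(t-s,x)$ is at most $C_sw(t,x)$, so it is a multiple of $w$. Hence $w=e^{\alpha t}w_0(x)$ for some $\alpha\in\R$. The Harnack inequality now gives $w_0>0$ and
\[
w_0(xy)\le C^{1+d_\K(\e,y)}w_0(x),
\]
where $d_\K$ is the horizontal distance and $C$ depends on $w$.

Suppose that $w_0$ is invariant under the layers of degree greater than $i$, as is trivially true for $i=N+1$. Let $z$ be the exponential of an element of degree $i$. Then $w(t,xz)=w(t,zx)$ is a solution dominated by a multiple of $w$, so $w_0(xz)=\chi w_0(x)$ for some $\chi>0$. If $i\ge2$, then $d_\K(\e,z^n)=|n|^{1/i}d_\K(\e,z)$ for $n\in\mathbb Z$, which forces $\chi=1$. Descending to $i=1$, we find that $Yw=\lambda'w$ for a real number $\lambda'$. Thus $(Y-\lambda)^2w=(\lambda'-\lambda)^2w\ge0$, a contradiction.
\end{proof}

\section{Semi-infinite Lie algebras and groups}\label{s.semi}

\begin{defn}[\cite{M}]
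A \emph{semi-infinite Lie algebra} is a Banach space $\g=W\oplus\fv$, with $\dim\fv=N<\infty$, carrying a continuous Lie bracket with values in $\fv$.
\end{defn}

As in \cite{M}, we assume that $\g$ is nilpotent. The Baker-Campbell-Hausdorff formula then turns $\g$ into a group $G$, and $\g_{CM}=H\oplus\fv$ into a subgroup $G_{CM}$. We fix a subspace $\fv_0\subset\fv$ with an inner product and form the Hilbert sum $\cH=H\oplus\fv_0$. We assume H\"ormander's condition:
\begin{equation}\label{e.hor}
\cH\text{ generates the Lie algebra }\g_{CM}.
\end{equation}
The case treated in \cite{M} is $\fv_0=\fv$.

\begin{example}
Let $\mathfrak n=V\oplus\fv$ be a stratified Lie algebra with first layer $V$ and $\fv=[\mathfrak n,\mathfrak n]$. Let $\lambda:W\to V$ be a continuous linear surjection, and let $\omega$ be a continuous skew form on $W$ with values in the last layer. Put
\[
[(w,v),(w',v')]=\big(0,[\lambda w+v,\lambda w'+v']_{\mathfrak n}+\omega(w,w')\big).
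\]
If $\omega$ vanishes on a subspace of $H$ that $\lambda$ maps onto $V$, then \eqref{e.hor} holds with $\fv_0=\{0\}$, and $\g$ has the same step as $\mathfrak n$.
\end{example}

\subsection{Length and distance}\label{s.length}

A control $c\in L^2([0,1],\cH)$ determines a path $\sigma$ in $G_{CM}$ by $\sigma^{-1}\dot\sigma=c$ and $\sigma_0=\e$. Its length is $\int_0^1|c_s|\,ds$. The endpoint $\sigma_1$ is a finite sum of iterated integrals of brackets of $c$ (see \cite[Section 4]{M}), so it depends continuously on $c$.

Let $d_\cH(x,y)$ be the infimum of the lengths of such paths with $\sigma_1=x^{-1}y$. By \eqref{e.hor}, each element of $\g_{CM}$ lies in a subalgebra generated by finitely many vectors of $\cH$. Chow's theorem therefore shows that $d_\cH$ is finite on $G_{CM}$. When $\fv_0=\fv$, it is the Riemannian distance $d_{CM}$.

\subsection{The second center}

The following is the Lie algebra form of a theorem of P.~Hall \cite{Hall}.

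\begin{lem}\label{l.hall}
Let $\g$ be any Lie algebra with $\dim[\g,\g]\le N$. Then
\[
\fz_2:=\{x\in\g:[x,\g]\text{ is central}\}
\]
has codimension at most $N^2+N^3$ and commutes with $[\g,\g]$.
\end{lem}

\begin{proof}
The centralizer $\g_0$ of $[\g,\g]$ has a linear complement $V$ of dimension at most $N^2$. For $x,y\in\g_0$ and $w\in\g$,
\[
[[x,y],w]=[[x,w],y]+[x,[y,w]]=0.
\]
Hence $\fz_2$ contains $\{x\in\g_0:[x,V]=0\}$, which has codimension at most $N^3$ in $\g_0$. The last assertion follows from the Jacobi identity.
\end{proof}

\begin{notation}\label{n.Z}
Let $(G,\cH)$ be an $N$-structure, and put $S=\cH\cap\fz_2$. The span of $[S,S]$ is central and has some dimension $r\le N$. Choose a basis $Z_j=[x_j,y_j]$, $1\le j\le r$, of this span, with $x_j,y_j$ in the unit ball of $S$, so as to maximize $|\det(Z_1,\dots,Z_r)|$. By Cramer's rule,
\begin{equation}\label{e.Omega}
[x,y]=\sum_j\langle\Omega_jx,y\rangle Z_j
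\end{equation}
for $x,y\in S$, where each $\Omega_j$ is skew and $\|\Omega_j\|\le1$. We identify $z\in\R^r$ with $\sum z_jZ_j$.

Extend $\Omega_j$ by zero on $S^\perp\subset\cH$, and define $E_*\subset\cH$ by
\[
E_*^\perp=\{y\in S:[y,S^\perp]=0\}.
\]
Then $\dim E_*\le(N+1)(N^2+N^3)$, and \eqref{e.Omega} holds for all $x\in\cH$ and $y\in E_*^\perp$.
\end{notation}

\subsection{A sub-Laplacian of bounded trace}

The $\Omega_j$ need not have a common invariant subspace of bounded dimension containing $E_*$. Geometrically decaying weights provide a substitute.

\begin{prop}\label{p.A}
Let $(G,\cH)$ be an $N$-structure and $X\in\cH$ a unit vector. There are symmetric operators $A\ge0$ and $A_1,\dots,A_r$ on $\cH$ such that $AX=X$, $\tr A\le C$, and
\[
[\Delta,\Delta_A]=2\sum_jZ_j\Delta_{A_j},\qquad-c_1A\le A_j\le c_1A,
\]
where $c_1=2\sqrt{2N+2}$.
\end{prop}

\begin{proof}
Put $E_{-1}=\{0\}$, $E_0=E_*+\R X$, and $E_{k+1}=E_k+\sum_j\Omega_jE_k$ for $k\ge0$. Let $\theta=1/(2N+2)$. Define $A$ to be $\theta^k$ on $E_k\ominus E_{k-1}$, and $0$ on the orthogonal complement of $\bigcup_kE_k$. Since $\dim E_k\le(N+1)^k\dim E_0$, we have $\tr A\le2\dim E_0$.

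For $y\in E_*^\perp$, equation \eqref{e.Omega} gives $[\Delta,y]=-2\sum_jZ_j\,(\Omega_jy)$. Hence
\[
[\Delta,y^2]=-2\sum_jZ_j\Delta_{[\Omega_j,\,y\otimes y]}.
\]
The operator $\mathrm{Id}-A$ is a linear combination of such $y\otimes y$. The commutator formula follows, with $A_j=A\Omega_j-\Omega_jA$.

Let $x_k$ be the component of $x\in\cH$ in $E_k\ominus E_{k-1}$. Since $\Omega_j$ is skew and maps $E_k$ into $E_{k+1}$, we have $\langle\Omega_jx_k,x_l\rangle=0$ unless $|k-l|=1$. Also, $\Omega_j$ preserves $\ker A$. Therefore
\begin{align*}
|\langle A_jx,x\rangle|&=2\Big|\sum_k(\theta^{k+1}-\theta^k)\langle\Omega_jx_k,x_{k+1}\rangle\Big|\\
&\le2\sum_k\theta^k|x_k||x_{k+1}|\le2\theta^{-1/2}\langle Ax,x\rangle.\qedhere
\end{align*}
\end{proof}

\section{Brownian motion}\label{s.BM}

\subsection{Factorization and finite dimensional approximations}

\begin{lem}\label{l.fac}
Let $(G,\cH)$ be an $N$-structure, and suppose that $\cH=E\oplus E^\perp$ with $E^\perp\subset\fz_2$. Let $\beta$ and $\gamma$ be independent Brownian motions in $E$ and $E^\perp$, each possibly run on a continuous deterministic clock, and let $k$ and $m$ be their developments. Then $m_t=\exp(\gamma_t+\frac12\int_0^t[\gamma,d\gamma])$, and the development of $\beta+\gamma$ is
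\[
g_t=k_tm_t\exp(a_t),\qquad a_t=\int_0^t[\gamma_s,d\beta_s].
\]
\end{lem}

\begin{proof}
All brackets with $\gamma_t$ are central. This gives the formula for $m_t$, and shows that $\Ad_{m_t^{-1}}x=x-[\gamma_t,x]$. For $g=km\exp(a)$ we obtain
\[
g^{-1}\circ dg=\Ad_{m^{-1}}\circ\,d\beta+d\gamma+da=d\beta+d\gamma.\qedhere
\]
\end{proof}

Now let $G$ be semi-infinite. By Lemma \ref{l.hall}, $W\cap\fz_2$ is a closed subspace of finite codimension in $W$. Choose an orthonormal basis $\{e_i\}\subset H_*$ of $H$ whose first $n_0$ elements span its annihilator, and put
\[
\Pi_n(w,v)=\Big(\sum_{i\le n}\langle w,e_i\rangle e_i,\,v\Big),\qquad G_n=\Pi_nG,\qquad\cH_n=\Pi_n\cH.
\]
By \eqref{e.hor}, $\fv$ is spanned by $\fv_0$ and finitely many iterated brackets of vectors in $\cH$. This remains true after applying $\Pi_n$ to those vectors, if $n$ is large. So $(G_n,\cH_n)$ is an $N$-structure for all large $n$.

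\begin{defn}\label{d.BM}
Let $B$ be Brownian motion in $W\oplus\fv_0$ with Cameron-Martin space $\cH$. Put $\beta=\Pi_{n_0}B$ and $\gamma=B-\beta$, and let $k$ be the development of $\beta$ in $G_{n_0}$. \emph{Brownian motion on $G$} is the process
\[
g_t=k_t\exp\Big(\gamma_t+\frac12\int_0^t[\gamma,d\gamma]+\int_0^t[\gamma,d\beta]\Big).
\]
The \emph{heat kernel measure} $\nu_t$ is the law of $g_t$, and $P_tf(x)=\E f(xg_t)$.
\end{defn}

The two integrals are double Wiener-It\^o integrals. They exist because the bracket is Hilbert-Schmidt on $\cH$.

\begin{prop}\label{p.approx}
Let $g^n$ be the development of $\Pi_nB$ in $G_n$. Then $\E\|g^n_t-g_t\|_\g^p\to0$ for all $t>0$ and $p<\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{l.fac}, $g^n_t$ is given by the formula in Definition \ref{d.BM} with $\Pi_n\gamma$ in place of $\gamma$. We have $\Pi_n\gamma_t\to\gamma_t$ in every $L^p$. The double integrals converge in $L^2$ by the Hilbert-Schmidt property, and hence in every $L^p$, since they lie in the second chaos. Finally, the group law is a continuous polynomial map, and $k_t$ has moments of all orders.
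\end{proof}

When $\fv_0=\fv$, the process constructed in \cite[Section 4.2]{M} is the limit of the same sequence, so the two definitions agree.

\emph{From here to the end of Section \ref{s.grad}, $(G,\cH)$ is an $N$-structure.}

\subsection{Central derivatives}

\begin{prop}\label{p.central}
For bounded Borel $f$ and $1\le j\le r$,
\[
|Z_jP_tf|\le\frac{\pi(N+4)}{t}\,P_t|f|.
\]
\end{prop}

\begin{proof}
It suffices to take $t=1$ and to treat $Z=[X,Y]$ with $X,Y\in S$ orthonormal. Apply Lemma \ref{l.fac} with $E^\perp=\mathrm{span}(X,Y)$. Then
\[
g_1=k_1\exp(\gamma_1+a_1+\mathcal AZ),
\]
where $\mathcal A$ is the L\'evy area of the planar motion $\gamma$. Given $\beta$, the pair $(\gamma_1,a_1)$ is determined by at most $N+2$ Wiener integrals of $\gamma$, because $a_1=\int_0^1[d\gamma_s,\beta_1-\beta_s]\in[\g,\g]$. Condition on $\beta$ and on these integrals. As $Z$ is central, it is enough to show that $\mathcal A$ has a conditional density $\varrho$ with $|\varrho'|\le\pi(N+4)\varrho$.

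L\'evy's formula reads
\[
\E e^{i\lambda\mathcal A}=\frac1{\cosh(\lambda/2)}=\prod_{k\ge1}\Big(1+\frac{\lambda^2}{\pi^2(2k-1)^2}\Big)^{-1}.
\]
So the quadratic form defining $\mathcal A$ has eigenvalues $\pm1/(2\pi(2k-1))$, each of multiplicity two. Conditionally,
\[
\mathcal A=\text{const}+\sum_n\big(\mu_n(\zeta_n^2-1)+b_n\zeta_n\big),
\]
where the $\zeta_n$ are independent standard normal variables, and the $\mu_n$ are the eigenvalues of the compression of the form to a subspace of codimension at most $N+2$. By the min-max principle, two of the $\mu_n$ are at least $\mu_*:=1/(2\pi(N+4))$, and two are at most $-\mu_*$.

For $\mu\ge\mu_*$, a translate of $\mu\zeta^2+b\zeta$ has characteristic function
\[
(1-2i\mu\lambda)^{-1/2}\exp\Big(\frac{b^2}{8\mu^2}\big((1-2i\mu\lambda)^{-1}-1\big)\Big).
\]
This is a gamma law convolved with a compound Poisson law. Its L\'evy density on $(0,\infty)$ is at least $(2x)^{-1}e^{-x/(2\mu_*)}$, whatever the value of $b$. The sum of our four distinguished terms is therefore infinitely divisible, with L\'evy density at least $|x|^{-1}e^{-|x|/(2\mu_*)}$ on $\R$. The latter is the L\'evy density of the Laplace law $(4\mu_*)^{-1}e^{-|x|/(2\mu_*)}dx$. Hence $\varrho$ is the convolution of this Laplace density with a probability measure, and $|\varrho'|\le\varrho/(2\mu_*)$.
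\end{proof}

The $Z_j$ commute with $P_t$, so the proposition can be iterated by splitting the time interval. If $f\ge0$ is bounded and $F=P_tf$ with $t\ge1/2$, we obtain
\begin{equation}\label{e.creg}
|\partial_z^\alpha F(x\exp z)|\le C_\alpha e^{C|z|}F(x)\qquad(x\in G,\ z\in\R^r,\ |\alpha|\ge0).
\end{equation}

\subsection{Running a few coordinates for extra time}

\begin{notation}\label{n.E}
Let $E_*\subset E\subset\cH$ and $d=\dim E$. Constants may now depend on $d$, which will be bounded in every application. With $\beta,\gamma,k,m$ as in Lemma \ref{l.fac}, put
\[
P^E_tf(x)=\E f(xk_t),\qquad P_t^\perp f(x)=\E f(xm_t).
\]
Identify $E$ with $\R^d$, and let $\varpi:\K\to G$ be the homomorphism extending this identification. Then $k_t=\varpi(\xi_t)$.
\end{notation}

\begin{prop}\label{p.extra}
For each $T\ge1$ there is $C_T$ such that, for Borel $0\le f\le1$, $0<\tau\le1/8$ and $0\le h\le\tau$,
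\[
P^E_\tau P^\perp_hP_{1-h}f\le C_T\big(P_1f+e^{-T/\tau}\big).
\]
\end{prop}

\begin{proof}
Put $F=P_{1/2}f$ and $\sigma=\tau-h$. We will move the extra time $\sigma$ to an interval on which $\beta$ has a typical increment, and absorb it there.

Let $U$ be a finite product of operators $P_t$, $P^E_t$ and $P_t^\perp$. Read from left to right, it is a schedule that runs both motions, only $\beta$, or only $\gamma$. Let $t_1$ and $t_2$ be the total running times of $\beta$ and $\gamma$. Let $\theta_U(s)$ be the time on the clock of $\gamma$ when the clock of $\beta$ shows $s$; this is defined for all but finitely many $s$. By Lemma \ref{l.fac},
\[
UF(x)=\E F_U,\qquad F_U:=F(xk_{t_1}m_{t_2}\exp a_U),\qquad a_U:=\int_0^{t_1}[\gamma_{\theta_U(s)},d\beta_s].
\]
Every schedule below has $t_1\le1$, $t_2=1/2$ and $|\theta_U(s)-s|\le2\tau$.

Suppose that $U$ and $U'$ are two such schedules with the same $t_1$. By \eqref{e.Omega}, the $j$th coordinate of $a_U-a_{U'}$ has the form
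\[
\iint\chi(s,s')\langle\Omega_j\,d\beta_s,d\gamma_{s'}\rangle,\qquad|\chi(s,s')|\le1_{\{|s-s'|\le2\tau\}}.
\]
This is a bilinear form in two independent white noises. Its singular values $s_n$ satisfy $s_n\le4\tau$ by Schur's test, and $\sum s_n^2\le4d\tau$. Its moment generating function at $\lambda=\pm1/(8\tau)$ is thus
\[
\prod_n(1-\lambda^2s_n^2)^{-1/2}\le\exp\Big(\lambda^2\sum_ns_n^2\Big)\le e^{d/(16\tau)}.
\]
It follows that $\PP(|a_U-a_{U'}|>C_T)\le e^{-T/\tau}$ for a suitable $C_T$. By \eqref{e.creg} and $F\le1$, every event $\mathcal E$ satisfies
\begin{equation}\label{e.swap}
\E[F_U;\mathcal E]\le C_T\,\E[F_{U'};\mathcal E]+e^{-T/\tau}.
\end{equation}

Now take $U=P^E_\tau P^\perp_hP_{1/2-h}$. Let $n=\lfloor1/(4\tau)\rfloor\ge1/(8\tau)$, and for $0\le i<n$ put
\[
U_i=P_{2i\tau}P^E_{\tau+\sigma}P_\tau^\perp P_{1/2-(2i+1)\tau},\qquad
V_i=P_{2i\tau}P^E_{\tau}P_\tau^\perp P_{1/2-(2i+1)\tau}.
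\]
The schedules $U$ and $U_i$ have $t_1=1/2+\sigma$, while $V_i$ and $P_{1/2}$ have $t_1=1/2$. The events
\[
\mathcal E_i=\{|\xi_{2i\tau}^{-1}\,\xi_{2i\tau+\tau+\sigma}|\le R\sqrt\tau\}
\]
are independent, and each fails with probability at most $Ce^{-cR^2}$. Choose $R$, depending on $T$, so that the probability that at least half of them fail is at most $2^n(Ce^{-cR^2})^{n/2}\le e^{-T/\tau}$. Then \eqref{e.swap} gives
\[
UF(x)\le e^{-T/\tau}+\frac2n\sum_i\E[F_U;\mathcal E_i]\le3e^{-T/\tau}+\frac{C_T}n\sum_i\E[F_{U_i};\mathcal E_i].
\]
The endpoint of the schedule $U_i$ is a product of four independent increments, and $\mathcal E_i$ restricts only the lift to $\K$ of the second. By \eqref{e.gauss}, $q_{\tau+\sigma}(y)\le C_Tq_\tau(y)$ for $|y|\le R\sqrt\tau$. Hence $\E[F_{U_i};\mathcal E_i]\le C_TV_iF(x)$. A last use of \eqref{e.swap} gives $V_iF\le C_TP_{1/2}F+e^{-T/\tau}$, and $P_{1/2}F=P_1f$.
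\end{proof}

\section{Gradient estimates}\label{s.grad}

\begin{notation}
Until Theorem \ref{t.grad}, $f$ is a Borel function with $0\le f\le1$ which is not almost everywhere zero. We write $p=p_1$, $\nu=\nu_1$, and
\[
u=P_1f,\qquad u_0=u(\e),\qquad\Lambda=\log(e/u_0).
\]
Thus $\Lambda\ge1$ and $e^{-\Lambda}\le u_0$. A \emph{word of length $j$} is a differential operator $\cY=Y_1\cdots Y_j$, where the $Y_i$ are unit vectors in $\cH$. We put $\rho_\cY=\cY p/p$.
\end{notation}

\subsection{Logarithmic derivatives}

For $E$ as in Notation \ref{n.E} and $0<h\le1/2$, define
\[
v_h(t,x)=P^E_tP^\perp_hP_{1-h}f(\varpi x),\qquad t>0,\ x\in\K.
\]
This is a nonnegative solution of the heat equation on $\K$, a group of bounded dimension. For small $h$, the function $v_h(h,\cdot)$ approximates $u\circ\varpi$.

\begin{lem}\label{l.dec}
For each $j\ge0$ there are $h_0,c,C$ such that, for $h\le h_0$, $x\in\K$, and every word $\cY$ of length $j$ in vectors of $E$,
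\begin{align}
h^{j/2}|\cY v_h(h,x)|&\le Cv_h(Lh,x),\label{e.dec1}\\
h^{j/2}|(\cY u)(\varpi x)-\cY v_h(h,x)|&\le Ch^{1/4}v_h(Lh,x)+Ce^{-ch^{-3/2}}.\label{e.dec2}
\end{align}
\end{lem}

\begin{proof}
Let $F=P_{1-h}f$. By Lemma \ref{l.fac},
\[
u(\varpi x)=\E F(\varpi(x\xi_h)m_h\exp a_h),\qquad v_h(t,x)=\E F(\varpi(x\xi_t)m_h).
\]
Condition on $\gamma$, rescale $\beta$ to unit time, and put
\[
\Phi(y,z)=F\big(\varpi(x\,\delta_{\sqrt h}y)\,m_h\exp z\big).
\]
By \eqref{e.creg}, Lemma \ref{l.mall} applies to $\Phi$. The operator $h^{j/2}\cY$ in $x$ becomes a product of $j$ right invariant fields in $y$. By \eqref{e.Omega}, $a_h$ becomes a Wiener integral whose integrand has norm at most
\[
\eta=C\sqrt h\,\sup_{s\le h}|\gamma'_s|,
\]
where $\gamma'$ is the orthogonal projection of $\gamma$ onto $\sum_i\Omega_iE$. This space has dimension at most $Nd$, so $\PP(\eta>hs)\le Ce^{-cs^2}$.

Now average the two estimates of Lemma \ref{l.mall} over $\gamma$. The quantity $\E[\Phi(\xi_L,0)\mid\gamma]$ is at most $1$ and has mean $v_h(Lh,x)$. This gives \eqref{e.dec1}. For \eqref{e.dec2}, the event $\{\eta\le h^{1/4}\}$ contributes the first term. Its complement contributes at most $C\,\E[\eta e^{C\eta^2};\eta>h^{1/4}]\le Ce^{-ch^{-3/2}}$ when $h$ is small.
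\end{proof}

\begin{prop}\label{p.score}
For every word $\cY$ of length $j\ge1$,
\begin{equation}\label{e.score}
|\cY u(\e)|\le C_j\Lambda^{j/2}u_0.
\end{equation}
Consequently $\nu(|\rho_\cY|>s)\le2e\exp(-(s/C_j)^{2/j})$ for $s>0$, and $\|\rho_\cY\|_{L^q(\nu)}\le C_j'q^{j/2}$ for $q\ge1$.
\end{prop}

\begin{proof}
Let $E$ be spanned by $E_*$ and the letters of $\cY$. Take $h=\Lambda^{-1}\min(h_0,1/(8L))$. Proposition \ref{p.extra} with $T=1$ gives $v_h(Lh,\e)\le Cu_0$. Also $e^{-ch^{-3/2}}\le Ce^{-1/h}\le Cu_0$. So Lemma \ref{l.dec} gives \eqref{e.score}.

By the symmetry of $p$, we have $\cY u(\e)=\int f(y^{-1})\rho_\cY(y)\,d\nu(y)$. Let $U=\{\pm\rho_\cY>s\}$, and suppose that $\nu(U)>0$. Taking $f(y)=1_U(y^{-1})$ gives $s\le C_j(\log(e/\nu(U)))^{j/2}$. This is the tail bound, and the moment bound follows by integration.
\end{proof}

The next estimate is an approximate form of Hamilton's matrix inequality \cite{Ham}. It is essential that $\eps$ can be taken arbitrarily small.

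\begin{prop}\label{p.hess}
For each $\eps>0$ there is $C_\eps\ge1$ such that, with
\[
\phi_\eps(s)=s\big(\eps\log(e/s)+C_\eps\big),\qquad\phi_\eps(0)=0,
\]
all unit vectors $Y\in\cH$ and all $t>0$ satisfy
\[
Y^2P_tf\ge\frac{(YP_tf)^2}{P_tf}-\frac1t\,\phi_\eps(P_tf).
\]
\end{prop}

\begin{proof}
We work at $t=1$ and $x=\e$. By Proposition \ref{p.score}, it suffices to treat $\Lambda$ larger than a threshold depending on $\eps$ and $N$. Take $E=E_*+\R Y$; its dimension has only boundedly many possible values. For $M\ge1$ put $h=M/\Lambda$ and
\[
w(t,x)=u_0^{-1}\,v_h\big(h+t/\Lambda,\ \delta_{\Lambda^{-1/2}}x\big).
\]
This is a nonnegative solution of the heat equation on $(-M,\infty)\times\K$. Below, $o(1)$ refers to $\Lambda\to\infty$ with $M$ fixed, uniformly in the $N$-structure, in $f$ and in $Y$.

Proposition \ref{p.extra} with $T=LM+1$ bounds both $v_h(Lh,\e)$ and $v_h(Lh+1/\Lambda,\e)$ by $C_Mu_0$. Also $e^{-ch^{-3/2}}=o(1)u_0$. Thus \eqref{e.dec2} gives
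\begin{equation}\label{e.jet}
Y^jw(0,\e)=\Lambda^{-j/2}\,\frac{Y^ju(\e)}{u_0}+o(1),\qquad j=0,1,2.
\end{equation}
Integrating \eqref{e.dec2} with $j=0$ against $q_{1/\Lambda}(x)\,dx$ gives
\[
w(1,\e)=u_0^{-1}P^E_{1/\Lambda}P_1f(\e)+o(1).
\]
Apply Proposition \ref{p.extra} once more, now with $T=1$ and with its parameter $h$ equal to $0$. We obtain $w(1,\e)\le C_0$ for large $\Lambda$, where $C_0$ \emph{does not depend on $M$}. By \eqref{e.score}, we may also assume that $\lambda:=\Lambda^{-1/2}Yu(\e)/u_0$ satisfies $|\lambda|\le C_0$.

Now choose $M$ from Lemma \ref{l.ancient} for $\eps/2$ and $C_0$. By \eqref{e.jet},
\[
\frac1\Lambda\left(\frac{Y^2u(\e)}{u_0}-\frac{(Yu(\e))^2}{u_0^2}\right)=(Y-\lambda)^2w(0,\e)+o(1)\ge-\eps
\]
for all sufficiently large $\Lambda$.
\end{proof}

\subsection{Commutation with the semigroup}

In this subsection we also assume that $f$ is smooth and constant outside a compact set. We fix a unit vector $X\in\cH$, and put
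\[
\cD=P_1|\nabla f|(\e).
\]

\begin{prop}\label{p.gron}
Let $A$ be as in Proposition \ref{p.A}. There is a constant $C$, independent of $\eps$, such that
\[
\frac{(Xu(\e))^2}{u_0}\le C\,|P_1\Delta_Af(\e)|+C\phi_\eps(u_0).
\]
\end{prop}

\begin{proof}
Write $J_\Sigma(s,f)=P_s\Delta_\Sigma P_{1-s}f(\e)$ and $b=4\pi(N+4)$. We first show that, for $\Sigma\ge0$ and $0\le s\le1$,
\begin{equation}\label{e.key}
|J_\Sigma(s,Z_jf)|\le b\,\big(J_\Sigma(s,f)+8\,\phi_\eps(u_0)\tr\Sigma\big).
\end{equation}
Let $s\le1/2$, and put $f_\pm=\frac12(1\pm b^{-1}Z_j)P_{1/4}f$. By Proposition \ref{p.central}, $0\le f_\pm\le P_{1/4}f\le1$. Diagonalizing $\Sigma$ and using Proposition \ref{p.hess}, we get
\[
\Delta_\Sigma P_{3/4-s}f_\pm\ge-4\,\phi_\eps(P_{3/4-s}f_\pm)\tr\Sigma.
\]
The function $\phi_\eps$ is increasing and concave on $[0,1]$. Applying $P_s$ and Jensen's inequality therefore gives
\[
\tfrac12\big(J_\Sigma(s,f)\pm b^{-1}J_\Sigma(s,Z_jf)\big)\ge-4\,\phi_\eps(u_0)\tr\Sigma,
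\]
which is \eqref{e.key}.

For $s\ge1/2$, put $\check f(x)=f(x^{-1})$. If $g'$ is an independent copy of $g$, then
\[
J_{y\otimes y}(s,f)=\partial_\tau^2\big|_{\tau=0}\,\E f(g_s\exp(\tau y)g'_{1-s}).
\]
Since the heat kernel measures are inversion invariant, $J_\Sigma(s,f)=J_\Sigma(1-s,\check f)$. Also $(Z_jf)^\vee=-Z_j\check f$ and $P_1\check f(\e)=u_0$. So \eqref{e.key} follows from the first case.

Now let $y(s)=J_A(s,f)+8\phi_\eps(u_0)\tr A$. By Proposition \ref{p.A},
\[
y'(s)=\tfrac12P_s[\Delta,\Delta_A]P_{1-s}f(\e)=\sum_jJ_{A_j}(s,Z_jf).
\]
Write $A_j=\frac12(c_1A+A_j)-\frac12(c_1A-A_j)$, and apply \eqref{e.key} to these two nonnegative operators, whose sum is $c_1A$. This gives $|y'|\le rbc_1y$, and hence $y(0)\le e^{rbc_1}y(1)$. Finally, $AX=X$ and $A\ge0$, so Proposition \ref{p.hess} gives $y(0)\ge(Xu(\e))^2/u_0$. Since $\tr A\le C$, the proof is complete.
\end{proof}

\begin{lem}\label{l.trunc}
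Let $Y\in\cH$ be a unit vector, and let $\psi$ be smooth with $\psi,Y\psi\in L^4(\nu)$. If $0\le F\le1$ is smooth and $YF$ is bounded, then for all $R>0$
\[
\Big|\int\psi\,YF\,d\nu\Big|\le R\int|YF|\,d\nu+C\big(\|\psi\|_4+\|Y\psi\|_4\big)\,\nu(|\psi|>R)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\psi_R=(-R)\vee\psi\wedge R$. Its contribution is bounded by the first term. The remainder $\psi-\psi_R$ is locally Lipschitz, and integration by parts bounds its contribution by $\int_{\{|\psi|>R\}}(|Y\psi|+|\psi\rho_Y|)\,d\nu$. Now use H\"older's inequality and Proposition \ref{p.score}.
\end{proof}

Proposition \ref{p.gron} is effective when $u_0$ is small. For the remaining range we adapt the method of \cite{DrM,M08}, which expresses a right invariant derivative through brackets and then integrates by parts.

\begin{lem}\label{l.bulk}
For all $R>0$, we have $|Xu(\e)|\le CR\,\cD+C/R$.
\end{lem}

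\begin{proof}
Define $E$ by $E^\perp=\{y\in E_*^\perp:y\perp X,\ [y,X]=0\}$. Then $X\in E$ and $\dim E\le C$. By Lemma \ref{l.hall}, $E^\perp$ commutes with $\R X+[\g,\g]$. Lemma \ref{l.fac} therefore gives $\Ad_{g_1^{-1}}X=\Ad_{k_1^{-1}}X$. Expanding $\Ad_{\xi_1^{-1}}X$ in the Lie algebra of $\K$, we get
\[
Xu(\e)=\E\big[\big((\Ad_{g_1^{-1}}X)f\big)(g_1)\big]=\sum_\cY\E\big[c_\cY(\xi_1)\,\cY f(g_1)\big].
\]
The sum is over the words of length $1$ to $N+1$ in an orthonormal basis of $E$. The $c_\cY$ are polynomials on $\K$ with bounded degrees and coefficients.

Let $\tilde G$ be the connected subgroup of $G\times\K$ generated by the pairs $(x,x_E)$, where $x\in\cH$ and $x_E$ is its projection onto $E$. With this copy of $\cH$, it is an $(N+\dim\K)$-structure, and its Brownian motion is $(g_t,\xi_t)$. Let $\tilde\nu=\tilde p\,dx$ be its heat kernel measure at time $1$. For $\cY=Y_1\cdots Y_j$, integration by parts on $\tilde G$ gives
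\[
\E[c_\cY(\xi_1)\,\cY f(g_1)]=\int\psi\,Y_jf\,d\tilde\nu,\qquad\psi=(-1)^{j-1}\,\frac{Y_{j-1}\cdots Y_1(c_\cY\tilde p)}{\tilde p}.
\]
By the Leibniz rule, \eqref{e.gauss}, and Proposition \ref{p.score} on $\tilde G$, both $\psi$ and $Y_j\psi$ have $L^4(\tilde\nu)$ norm at most $C$. Apply Lemma \ref{l.trunc} on $\tilde G$ and Chebyshev's inequality, and sum over $\cY$.
\end{proof}

Let $I:[0,1]\to[0,\infty)$ be the Gaussian isoperimetric function, that is, the standard normal density composed with the inverse of its distribution function. It satisfies $II''=-1$ and $I(s)=I(1-s)$, and it is comparable to $s\sqrt{\log(e/s)}$ on $(0,1/2]$.

\begin{prop}\label{p.def}
There is a constant $C_*$, and for each $\delta>0$ a constant $C_\delta$, such that
\begin{align}
|\nabla P_tf|&\le C_*t^{-1/2}I(P_tf),\label{e.rev}\\
|\nabla P_tf|&\le\delta\,t^{-1/2}I(P_tf)+C_\delta P_t|\nabla f|.\label{e.def}
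\end{align}
\end{prop}

\begin{proof}
We work at $t=1$ and $x=\e$, with $f$ nonconstant. Replacing $f$ by $1-f$ if necessary, we assume $u_0\le1/2$. Then $I(u_0)$ is comparable to $u_0\sqrt\Lambda$, and \eqref{e.rev} is \eqref{e.score}.

For a unit vector $Y$, we have $P_1Y^2f(\e)=-\int\rho_Y\,Yf\,d\nu$ and $Y\rho_Y=\rho_{YY}-\rho_Y^2$. Apply Lemma \ref{l.trunc} with $R$ a large multiple of $\sqrt\Lambda$. By Proposition \ref{p.score},
\[
|P_1Y^2f(\e)|\le C\sqrt\Lambda\,\cD+Cu_0.
\]
Since $A\ge0$ and $\tr A\le C$, the same bound holds for $P_1\Delta_Af(\e)$. Proposition \ref{p.gron} now gives
\[
(Xu(\e))^2\le Cu_0\sqrt\Lambda\,\cD+C(\eps\Lambda+C_\eps)u_0^2.
\]
Choose $\eps$ with $C\eps\le\delta^2/8$, and then $\Lambda_0$ with $CC_\eps\le\delta^2\Lambda_0/8$. For $\Lambda\ge\Lambda_0$, the arithmetic-geometric mean inequality yields
\[
|Xu(\e)|\le\delta u_0\sqrt\Lambda+C_\delta\cD.
\]
For $\Lambda<\Lambda_0$ we have $u_0\sqrt\Lambda\ge e^{-\Lambda_0}$, and the same estimate follows from Lemma \ref{l.bulk} with $R$ large. Since $X$ and $\delta$ are arbitrary, this proves \eqref{e.def}.
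\end{proof}

\subsection{The gradient bound}

It remains to remove the first term on the right of \eqref{e.def}. We use the semigroup interpolation of Bakry and Ledoux \cite{BL}, in which this term can be absorbed once $\delta$ is small.

\begin{thm}\label{t.grad}
For every $N$ there is $\kappa=\kappa(N)<\infty$ such that, on every $N$-structure,
\[
|\nabla P_tf|\le\kappa\,P_t|\nabla f|
\]
for all $t>0$ and all smooth $f$ whose derivatives have polynomial growth.
\end{thm}

\begin{proof}
By scaling, translation and a cutoff, we may take $t=1$, $x=\e$ and $f\in C_c^\infty(G)$. Let $s>0$ be a regular value of $f$ such that $U=\{f>s\}$ is nonempty. Let $\sigma_U$ be the horizontal perimeter measure of $U$, that is, Euclidean surface measure on $\partial U$ multiplied by $|\nabla f|/|\nabla_{\mathrm{Euc}}f|$. Put $\mathcal P=\int p\,d\sigma_U$.

Let $\chi_n$ be smooth increasing functions that rise from $0$ to $1$ on $[s,s+1/n]$. Then $\chi_n(f)\to1_U$ pointwise, and $|\nabla\chi_n(f)|\,dx\to\sigma_U$ weakly by the coarea formula. Thus \eqref{e.rev} and \eqref{e.def} hold for $1_U$, with $P_t|\nabla f|(x)$ replaced by $\int p_t(x^{-1}y)\,d\sigma_U(y)$.

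For $0<t\le1$, let $\Theta(t)=P_{1-t}[I(P_t1_U)](\e)$. It\^o's formula and $II''=-1$ give
\[
\Theta'(t)=\frac12P_{1-t}\left[\frac{|\nabla P_t1_U|^2}{I(P_t1_U)}\right](\e);
\]
the integrand is bounded by \eqref{e.rev}. Estimate one factor of the gradient by \eqref{e.rev}, and the other by \eqref{e.def} with $\delta=1/(2C_*)$. By the semigroup property,
\begin{equation}\label{e.ode}
\Theta'(t)\le\frac{\Theta(t)}{4t}+\frac{C\mathcal P}{\sqrt t},\qquad\text{that is,}\qquad\big(t^{-1/4}\Theta\big)'\le Ct^{-3/4}\mathcal P.
\end{equation}

We claim that $\Theta(t)=O(t^{1/3})$ as $t\to0$. Here the implied constants may depend on $G$ and $U$. Fix a left invariant Riemannian metric. The set of points within distance $t^{1/3}$ of the compact hypersurface $\partial U$ has volume $O(t^{1/3})$, and $p_{1-t}$ is uniformly bounded for $t\le1/2$. Off this set, $|P_t1_U-1_U|$ is at most the probability that $g_t$ is at distance at least $t^{1/3}$ from $\e$. That probability is $O(t^k)$ for every $k$, since the $q$th moment of the distance is $O(t^{q/2})$. As $I(s)\le C\sqrt{s(1-s)}$, the claim follows.

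Hence $t^{-1/4}\Theta(t)\to0$, and integrating \eqref{e.ode} gives $I(\nu(U))=\Theta(1)\le C\mathcal P$. By \eqref{e.rev},
\[
|\nabla P_11_U(\e)|\le\kappa\int p\,d\sigma_U,
\]
with $\kappa$ depending only on $N$. The same holds for the level sets of $-f$. Since $f=\int_0^\infty(1_{\{f>s\}}-1_{\{-f>s\}})\,ds$, Sard's theorem and the coarea formula give $|\nabla P_1f(\e)|\le\kappa\int|\nabla f|\,d\nu$.
\end{proof}

\section{Heat kernel measure}\label{s.hkm}

We return to a nilpotent semi-infinite group $G$ satisfying \eqref{e.hor}, with $N=\dim\fv$. Throughout, $\kappa=\kappa(N)$ is the constant of Theorem \ref{t.grad}, and $\nu_t^n$ is the law of $g_t^n$. Each $\nu^n_t$ is inversion invariant, and so is $\nu_t$ by Proposition \ref{p.approx}.

\begin{notation}
Let $\cF$ be the algebra of Fr\'echet smooth functions on $G$ which, together with each of their derivatives, have polynomial growth. For $f\in\cF$, define $\nabla f:G\to\cH$ by $\langle\nabla f,X\rangle=Xf$ for $X\in\cH$.
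\end{notation}

The algebra $\cF$ contains the cylinder polynomials, is dense in $L^q(\nu_t)$ for $q<\infty$, and is preserved by left invariant vector fields. By Proposition \ref{p.approx}, $\int\phi\,d\nu_t^n\to\int\phi\,d\nu_t$ for every continuous $\phi$ of polynomial growth. This applies in particular to $\phi=|\nabla f|^q$ with $f\in\cF$.

\subsection{Quasi-invariance and Radon-Nikodym derivative estimates}

\begin{thm}\label{t.quasi}
Let $t>0$ and $h\in G_{CM}$. The laws of $hg_t$ and $g_th$ are equivalent to $\nu_t$. Their densities $\mathcal Z_h^l$ and $\mathcal Z_h^r$ satisfy, for all $p\in[1,\infty)$,
\[
\|\mathcal Z_h^l\|_{L^p(\nu_t)},\ \|\mathcal Z_h^r\|_{L^p(\nu_t)}\le\exp\left(\frac{\kappa^2(p-1)}{2t}\,d_\cH(\e,h)^2\right).
\]
If $h\in G\setminus G_{CM}$, both laws are singular with respect to $\nu_t$.
\end{thm}

\begin{proof}
We derive a Harnack inequality by Wang's method \cite{Wang}, and pass to the limit as in \cite{M,BGM}. Let $p>1$ and $q=p/(p-1)$. Let $c$ be a control of length $l$ with endpoint $h$. The control $\Pi_nc$ has length at most $l$, and its endpoint $h_n\in G_n$ converges to $h$ by Section \ref{s.length}. Let $\sigma:[0,t]\to G_n$ traverse the corresponding path from $h_n$ to $\e$ at constant speed, which is at most $l/t$.

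Take $f\in C_b(G)$ with $\inf f>0$. Using the semigroup of $G_n$, put $F_s=P_{t-s}f$ and $\phi(s)=P_s[F_s^q](\sigma_s)$. By Theorem \ref{t.grad}, for almost every $s$,
\begin{align*}
\phi'(s)&\ge P_s\left[F_s^q\left(\frac{q(q-1)}2|\nabla\log F_s|^2-\frac{\kappa ql}t|\nabla\log F_s|\right)\right](\sigma_s)\\
&\ge-\frac{q\kappa^2l^2}{2(q-1)t^2}\,\phi(s).
\end{align*}
Integrate over $[0,t]$ and take $q$th roots. Since $1/(q-1)=p-1$,
\[
\E f(h_ng^n_t)\le\|f\|_{L^q(\nu_t^n)}\exp\left(\frac{\kappa^2(p-1)l^2}{2t}\right).
\]
Let $n\to\infty$ and then $l\downarrow d_\cH(\e,h)$. It follows that $f\mapsto\E f(hg_t)$ is bounded on $C_b(G)$ in the $L^q(\nu_t)$ norm, with the stated bound. It is therefore represented by some $\mathcal Z_h^l\in L^p(\nu_t)$. Since $C_b(G)$ determines finite Borel measures, $\mathcal Z_h^l$ is the density of the law of $hg_t$. Applying this to $h^{-1}$ gives equivalence. The statement for $g_th$ follows by inversion, because $d_\cH(\e,h^{-1})=d_\cH(\e,h)$.

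For the last assertion we argue as in \cite{M}. The projection $G\to W$ is a homomorphism which carries $\nu_t$ to the Gaussian measure of variance $t$. The translates of that measure by elements of $W\setminus H$ are singular to it.
\end{proof}

\subsection{Integration by parts}

\begin{thm}\label{t.ibp}
For $t>0$ and $Y_1,\dots,Y_j\in\g_{CM}$, there is $\psi\in\bigcap_{p<\infty}L^p(\nu_t)$ such that
\[
\int_GY_1\cdots Y_jf\,d\nu_t=\int_Gf\psi\,d\nu_t\qquad\text{for all }f\in\cF.
\]
If the $Y_i$ are unit vectors in $\cH$, then $\|\psi\|_{L^p(\nu_t)}\le C(N,j)(p/t)^{j/2}$ for all $p>1$. The operator $\nabla$, with domain $\cF$, is closable from $L^2(\nu_t)$ to $L^2(\nu_t;\cH)$.
\end{thm}

\begin{proof}
Suppose first that the $Y_i$ are unit vectors in $\cH$, and let $q=p/(p-1)$. Integration by parts on $G_n$, Proposition \ref{p.score} and scaling give
\[
\Big|\int(\Pi_nY_1)\cdots(\Pi_nY_j)f\,d\nu_t^n\Big|\le C(N,j)(p/t)^{j/2}\|f\|_{L^q(\nu_t^n)}.
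\]
The expression $Y_1\cdots Y_jf(x)$ is multilinear in the $Y_i$, with norm growing polynomially in $x$. So we may let $n\to\infty$. Duality gives $\psi\in L^p(\nu_t)$, and $\psi$ does not depend on $p$ because $\cF$ is dense. The general case follows from \eqref{e.hor}, since each vector field in $\g_{CM}$ is a finite linear combination of products of horizontal ones.

Finally, let $\psi$ correspond to a single $Y\in\cH$. For $f,\phi\in\cF$,
\[
\int\langle\nabla f,\phi Y\rangle\,d\nu_t=\int f(\psi\phi-Y\phi)\,d\nu_t.
\]
Thus the adjoint of $\nabla$ is densely defined, and $\nabla$ is closable.
\end{proof}

\subsection{Logarithmic Sobolev inequality}

For $\phi\ge0$, write
\[
\mathrm{Ent}_{\nu_t}(\phi)=\int\phi\log\phi\,d\nu_t-\int\phi\,d\nu_t\,\log\int\phi\,d\nu_t.
\]

\begin{thm}\label{t.logsob}
For all $t>0$ and $f\in\cF$, we have $|\nabla P_tf|\le\kappa P_t|\nabla f|$ on $G$. For every $f$ in the domain of the closure of $\nabla$ in $L^2(\nu_t)$,
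\[
\mathrm{Ent}_{\nu_t}(f^2)\le2\kappa^2t\int_G|\nabla f|^2\,d\nu_t.
\]
\end{thm}

\begin{proof}
Let $x\in G$, and let $X$ be a unit vector in some $\cH_m$. For large $n$, apply Theorem \ref{t.grad} to $f(x\,\cdot)$ on $G_n$. This gives
\[
\left|\E\,\frac d{ds}\Big|_{0}f(x\exp(sX)g^n_t)\right|\le\kappa\,\E|\nabla f|(xg_t^n).
\]
Letting $n\to\infty$ gives $|XP_tf(x)|\le\kappa P_t|\nabla f|(x)$. Such $X$ are dense in the unit sphere of $\cH$, so the first assertion follows.

The second is a standard consequence of the gradient bound; compare \cite{BBBC}. On $G_n$, take $f\in C_c^\infty$ and $\phi=f^2+\eps$. By Theorem \ref{t.grad} and Cauchy-Schwarz,
\[
\mathrm{Ent}_{\nu_t^n}(\phi)=\frac12\int_0^tP_s\left[\frac{|\nabla P_{t-s}\phi|^2}{P_{t-s}\phi}\right](\e)\,ds
\le\frac{\kappa^2t}2\int\frac{|\nabla\phi|^2}\phi\,d\nu_t^n.
\]
The right side is at most $2\kappa^2t\int|\nabla f|^2d\nu_t^n$. Let $\eps\to0$, and use cutoffs to reach the restrictions to $G_n$ of functions in $\cF$. Letting $n\to\infty$ proves the inequality on $\cF$. Fatou's lemma extends it to the domain of the closure.
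\end{proof}

\begin{remark}\label{r.sharp}
Apart from the value of $\kappa$, the bound in Theorem \ref{t.quasi} is optimal. If $h=(w,0)$ with $w\in H$, then $d_\cH(\e,h)=\|w\|_H$. Projecting to $W$ and using the Cameron-Martin formula gives $\|\mathcal Z_h^l\|_p\ge\exp((p-1)\|w\|_H^2/(2t))$.

The constant in Theorem \ref{t.grad} must grow with $N$, by a computation from \cite{BB}. The gradient bound implies
\[
|\nabla P_1f|^2\le\kappa^2\int_0^1P_s|\nabla P_{1-s}f|^2\,ds=\kappa^2\big(P_1f^2-(P_1f)^2\big),
\]
and hence $\int\rho_Y^2\,d\nu\le\kappa^2$ for each unit vector $Y$. On a Carnot group, differentiating the identity $-\int p_t\log p_t=\text{const}+\frac Q2\log t$ gives $\sum_i\int\rho_{e_i}^2\,d\nu=Q$. The free step two group on $d$ generators has $Q=d^2$ and $N=d(d-1)/2$. For these values of $N$, therefore, $\kappa(N)^2\ge d\ge\sqrt{2N}$.
\end{remark}

\end{document}
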